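\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\bad}{bad}

\title{The distributed cost of boosting matching approximation:\\ tight upper and lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $\Theta(1)$-approximate maximum matching in a graph of maximum degree $\Delta$ takes $\Theta(\log\Delta/\log\log\Delta)$ distributed rounds. This work determines the factor by which that cost grows when the approximation is boosted to $1+\eps$. The factor is $\Theta(1/\eps)$ for all $\eps\ge(\log\Delta)^{-c}$, where $c>0$ is a constant.
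\begin{itemize}
\item In CONGEST, a new framework finds a $(1+\eps)$-approximate matching of a general graph, in expectation, in $O\big(\frac1\eps\cdot\frac{\log\Delta}{\log\log\Delta}\big)+\poly(1/\eps)\log^*n$ rounds. The framework of Mitrovi\'c and Sheu has overhead $\eps^{-10}\log(1/\eps)$.
\item Every randomized algorithm needs $\Omega\big(\frac1\eps\cdot\frac{\log\Delta}{\log(\log\Delta/\eps)}\big)$ rounds, even in LOCAL and on bipartite graphs. In the range above, this multiplies the bound of Kuhn, Moscibroda, and Wattenhofer by $1/\eps$.
\end{itemize}
The framework also has overhead $1/\eps$ in the leading term in sublinear-memory MPC.
\end{abstract}

\section{Introduction}
A matching in a graph $G=(V,E)$ is a set of pairwise disjoint edges, and $\mu(G)$ is the largest size of one. In distributed networks, finding a matching of size $\mu(G)$ requires information to cross the whole graph. One therefore asks for a $(1+\eps)$-approximation, that is, a matching of size at least $\mu(G)/(1+\eps)$.

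Constant-factor approximation is well understood. In terms of the maximum degree $\Delta$, it takes $\Theta(\log\Delta/\log\log\Delta)$ rounds \cite{KMW16,BCGS17}. The usual way to reach $1+\eps$ is a \emph{boosting framework}, which calls a constant-factor algorithm repeatedly. Its overhead in CONGEST was lowered from exponential in $1/\eps$ to polynomial by Fischer, Mitrovi\'c, and Uitto \cite{FMU22}, and then to $\eps^{-10}\log(1/\eps)$ by Mitrovi\'c and Sheu \cite{MS25}.

On the other side, long paths show that $\Omega(1/\eps)$ rounds are needed. To the best of our knowledge, no lower bound combined this with the dependence on $\Delta$. Thus it was possible that $O(\log\Delta)+\poly(1/\eps)$ rounds suffice, and that boosting needs no multiplicative overhead at all. This leaves a basic question:
\emph{By what factor is a $(1+\eps)$-approximation more expensive than a constant approximation?}

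\subsection{Our results}
The first result is an algorithm whose leading term is linear in $1/\eps$. Throughout, $\eps\in(0,1/4]$ and $\Delta\ge4$.

\begin{theorem}\label{thm:upper}
There is a randomized CONGEST algorithm that, on any $n$-vertex graph $G$ of maximum degree at most $\Delta$, outputs a matching of expected size at least $\mu(G)/(1+\eps)$ in
\[
O\Big(\frac1\eps\cdot\frac{\log\Delta}{\log\log\Delta}\Big)+\poly(1/\eps)\cdot\log^*n
\]
rounds.
\end{theorem}

The second result shows that this leading term cannot be improved by any algorithm, whether or not it is based on boosting.

\begin{theorem}\label{thm:lower}
Let $\Delta\ge(2/\eps)^{10}$. Every randomized LOCAL algorithm that outputs a matching of expected size at least $\mu(G)/(1+\eps)$ on all bipartite graphs of maximum degree at most $\Delta$ needs
\[
\Omega\Big(\frac1\eps\cdot\frac{\log\Delta}{\log(\log\Delta/\eps)}\Big)
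\]
rounds. The hard graphs have $\Delta^{O(\log\Delta/\eps)}$ vertices. In terms of $n$, the bound is $\Omega\big(\sqrt{\log n/(\eps\log\log n)}\big)$ for $\eps\ge\log\log n/\log n$.
\end{theorem}

\begin{corollary}\label{cor:tight}
There is a constant $c>0$ such that, for large $\Delta$ and all $\eps\ge(\log\Delta)^{-c}$, the randomized complexity of $(1+\eps)$-approximate matching on graphs with maximum degree $\Delta$ and $n\le2^\Delta$ is
\[
\Theta\Big(\frac1\eps\cdot\frac{\log\Delta}{\log\log\Delta}\Big).
\]
This holds in both LOCAL and CONGEST, and for both bipartite and general graphs.
\end{corollary}

So in this range, neither small messages nor odd cycles cost more than a constant factor. Table~\ref{tab} compares the bounds with earlier ones.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
Reference & Rounds & Setting\\\hline
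\cite{BCGS17} & $2^{O(1/\eps)}\cdot T$ & CONGEST\\\hline
\cite{FMU22} & $O(\eps^{-63}\cdot T)$ & CONGEST\\\hline
\cite{MS25} & $O(\eps^{-10}\log(1/\eps)\cdot T)$ & CONGEST\\\hline
\cite{BCGS17} & $O(\eps^{-3}\cdot T)$ & LOCAL\\\hline
\textbf{this work}, Theorem~\ref{thm:upper} & $O(\eps^{-1}\cdot T)+\poly(1/\eps)\log^*n$ & CONGEST\\\hline
\cite{KMW16} & $\Omega(T)$ & LOCAL\\\hline
\textbf{this work}, Theorem~\ref{thm:lower} & $\Omega(\eps^{-1}\cdot T)$ for $\eps\ge(\log\Delta)^{-O(1)}$ & LOCAL\\\hline
\end{tabular}
\caption{Bounds for $(1+\eps)$-approximate matching in general graphs. Here $T=\log\Delta/\log\log\Delta$. For \cite{FMU22,MS25}, $T$ is the time of the constant-factor oracle.}\label{tab}
\end{table}

The framework is not tied to one model. In MPC, the overhead in \cite{MS25} is $\eps^{-7}\log(1/\eps)$, and we obtain the following.

\begin{theorem}\label{thm:mpc}
Fix $\delta>0$ and let $\eps\ge(\log n)^{-O(1)}$. In MPC with $O(n^\delta)$ memory per machine and $\tilde O(|E|)+O(n^{1+\delta})$ total memory, a matching of expected size at least $\mu(G)/(1+\eps)$ can be computed in $O\big((\eps^{-1}\sqrt{\log n}+\poly(1/\eps))\log\log n\big)$ rounds.
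\end{theorem}

Two limitations should be noted. The additive $\poly(1/\eps)$ terms have large degree, so the upper bounds improve on earlier ones only when $1/\eps$ is at most a small power of $\log\Delta$, or of $\log n$ in MPC. Also, the distributed bounds are tight in $\Delta$ and $\eps$, but not as functions of $n$ alone. There the gap is open even for constant $\eps$.

\subsection{Related work}
\paragraph{Upper bounds.}
Lotker, Patt-Shamir, and Pettie \cite{LPP15} found $(1+\eps)$-approximate matchings in $O(\log n)$ rounds for fixed $\eps$, and \cite{BCGS17} reached the optimal dependence on $\Delta$. See \cite{AKO18,Har19} for deterministic and weighted results. In LOCAL, graph decompositions give $\tilde O(\log n/\eps)$ rounds \cite{CL23}, but they use large messages and depend on $n$.

After \cite{MS25}, Izumi, Kitamura, and Yamaguchi \cite{IKY25} gave faster distributed and streaming algorithms, the latter with $O(\eps^{-4})$ passes. Terao \cite{Ter26} and Chen \cite{Che26} reached $O(\eps^{-2})$ streaming passes, matching the auction algorithm for bipartite graphs \cite{ALT21}. A linear dependence on $1/\eps$, up to logarithmic factors, is known in streaming \cite{AG18,AJJST22,Ass24}. Those algorithms either assume a bipartite graph or solve a matching problem centrally.

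\paragraph{Lower bounds.}
The closest result is that of Kuhn, Moscibroda, and Wattenhofer \cite{KMW16}. It gives $\Omega(\log\Delta/\log\log\Delta)$ and $\Omega(\sqrt{\log n/\log\log n})$ rounds for constant approximation. Chang and Li \cite{CL23} prove $\Omega(\log n/\eps)$ bounds for problems such as independent set and vertex cover.

\paragraph{Sources of our techniques.}
Combining vertex prices, a stored sparse graph, and a constant approximation on the remaining edges is the approach of \cite{Ter26,Che26}. That very light edges barely affect small odd sets is a standard observation in stochastic matching \cite{BFHR19}. Our amortization over edge weights is inspired by Assadi \cite{Ass24}, and the bidding rule in Section~\ref{sec:congest} is adapted from \cite{BEKS19}. Hiding degrees by attaching ever denser small sets goes back to \cite{KMW16}; see also \cite{KMNT20}. The new ingredients are an oracle whose cost is shared among all its calls, and a way to chain hard instances without multiplying their degrees.

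\subsection{Paper organization}
Section~\ref{sec:overview} explains the ideas and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:framework} presents the framework, and Section~\ref{sec:congest} implements it in CONGEST. Section~\ref{sec:lower} proves the lower bound. Appendix~\ref{sec:mpc} treats MPC.

\section{Overview of our approach}\label{sec:overview}
\paragraph{Starting point.}
A constant-factor algorithm starts with weight $1/\Delta$ on each edge and raises it until an endpoint is nearly full. Its running time is the time needed to climb from $1/\Delta$ to $1$. Existing frameworks pay for this climb in every call. We keep the weights from one call to the next.

\paragraph{An oracle that may skip edges.}
We stop each call early, and say that an edge is \emph{skipped} if neither of its endpoints is nearly full by then. A skipped edge has gained a large factor, while any edge loses only a constant factor per call. No weight can exceed $1$. So if all calls together are as long as $1/\eps$ full climbs, each edge is skipped in at most an $\eps$ fraction of them. The number of calls affects only the additive term.

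\paragraph{The framework.}
We need a framework that tolerates such skips. Ours compares every call with one fixed maximum matching, so the skips cost only $\eps\mu(G)$ on average. Vertex prices keep the average of the answers nearly feasible. Edges that are used often move to a graph of degree $\poly(1/\eps)$, where the algorithm of \cite{MS25} handles blossoms in time independent of $\Delta$.

\paragraph{The lower bound.}
We build a chain of $\Theta(1/\eps)$ levels in which all vertices, except some in the first level, have the same degree. Vertices can learn their roles only by elimination, and only one role is exposed per round. Each level contains $k$ small sets of \emph{hubs}, whose degrees into the rest of the level's gadget grow geometrically. They must be exposed one after another before anything is learned about the next level.

Two features make the chain work. First, a gadget treats all later levels identically, so exposing it reveals nothing about them. Second, the edges that bring a later level up to the common degree stay within that level or go back to its predecessor. Hence the degrees of different gadgets add. The resulting degree is $(k/\eps)^{O(k)}$, and the last level stays hidden for $\Omega(k/\eps)$ rounds.

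\section{Preliminaries}\label{sec:prelim}
Logarithms are in base $2$. For $x\in\mathbb R^E_{\ge0}$, let $|x|=\sum_ex_e$, and let $x(v)=\sum_{e\ni v}x_e$ be the \emph{load} of $v$. We call $x$ a \emph{fractional matching} if all loads are at most $1$. We write $\mathbf 1_M$ for the indicator vector of $M$.

\subsection{Models of computation}
\paragraph{LOCAL and CONGEST.}
Each vertex is a processor with a unique $O(\log n)$-bit identifier, and knows $n$, $\Delta$, and $\eps$. In each synchronous round it may send a message to each neighbor. Messages are unbounded in LOCAL and have $O(\log n)$ bits in CONGEST. At the end, each vertex outputs its matched edge, if any.

\paragraph{MPC.}
The input is spread over machines of bounded memory. In one round, a machine may send and receive as much data as it can store. With $n^\delta$ memory per machine, sorting and aggregation take $O(1)$ rounds \cite{GSZ11}.

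\subsection{Known results}
\begin{lemma}[\cite{Edm65}]\label{lem:edmonds}
Let $x$ be a fractional matching such that $\sum_{e\subseteq S}x_e\le(|S|-1)/2$ for every vertex set $S$ of odd size. Then the support of $x$ contains a matching of size at least $|x|$.
\end{lemma}

\begin{lemma}[\cite{MS25,PR01}]\label{lem:low}
In graphs of maximum degree at most $d$, a $(1+\gamma)$-approximate maximum matching can be computed deterministically in $\poly(d/\gamma)\log^*n$ CONGEST rounds, with $\poly(d/\gamma)$ words per vertex.
\end{lemma}
This is the framework of \cite[Theorem~1.1 and Appendix~A]{MS25}. By Remark~1 there, its oracle is called only on graphs of degree $O(d/\gamma^3)$. As the oracle we use the maximal matching algorithm of \cite{PR01}, which takes $O(d'+\log^*n)$ rounds at degree $d'$.

\begin{lemma}[\cite{ES63}]\label{lem:girth}
For all $D,g\ge3$ there is a $D$-regular bipartite graph of girth at least $g$ with $D^{O(g)}$ vertices.
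\end{lemma}

\section{Boosting framework for a lenient oracle}\label{sec:framework}
In this section, $\eps\le1/100$ and $1/\eps$ is an even integer. Set
\[
\mu=\mu(G),\qquad \eta=\eps^2/9,\qquad Q=9/\eps^4 .
\]

\begin{definition}[Lenient oracle]\label{def:oracle}
A \emph{lenient oracle} receives adaptively chosen sets $U_1,\dots,U_Q\subseteq E$. On $U_t$, it returns a fractional matching $g_t$ supported on $U_t$ and a set $F_t\subseteq U_t$ of \emph{skipped} edges, such that:
\begin{itemize}
\item[(O1)] every edge of $U_t\setminus F_t$ has an endpoint $v$ with $g_t(v)\ge1/4$;
\item[(O2)] every edge of $G$ lies in at most $\eps Q$ of the sets $F_1,\dots,F_Q$.
\end{itemize}
The value of $g_t$ on an edge is known to both its endpoints.
\end{definition}

\begin{theorem}\label{thm:framework}
Given a lenient oracle, a matching of expected size at least $(1-26\eps)\mu$ can be computed with $\poly(1/\eps)\log^*n$ additional CONGEST rounds.
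\end{theorem}

\subsection{Matching with prices in low-degree graphs}
Given vertex prices $p$, let $r_{uv}=1-p_u-p_v$ and $r(M)=\sum_{e\in M}r_e$. We first reduce the maximization of $r(M)$ to the unweighted problem.

\begin{lemma}\label{lem:priced}
Let $H$ have maximum degree at most $d$, and let all prices be multiples of $\eps$ in $[0,2]$. In $\poly(d/\eps)\log^*n$ rounds, one can deterministically find a matching $M$ of $H$ such that $r(M)\ge r(M')-\eps\mu(H)$ for every matching $M'$ of $H$.
\end{lemma}
\begin{proof}
Discard isolated vertices, and let $\nu$ be the number of remaining ones. The endpoints of a maximal matching cover all edges, so $\nu\le2d\mu(H)$. Put $\gamma=\eps/(18d)$, $J=3/(2\eps)$, and $c_v=1/2-p_v$. For $j\in[J]$, let
\[
P_j=\{v:c_v\ge j\eps\},\qquad N_j=\{v:c_v\le-j\eps\}.
\]
A vertex is \emph{$j$-bad} for $M$ if it is unmatched and in $P_j$, or matched and in $N_j$. Let $\bad_j(M)$ count such vertices, and let $\beta_j$ be its minimum over all matchings. Since $r(M)$ is the sum of $c_v$ over matched vertices,
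\begin{equation}\label{eq:layers}
r(M)=\eps\sum_{j=1}^J\big(|P_j|-\bad_j(M)\big).
\end{equation}

\emph{One threshold.} Form $\hat H$ from two copies of $H$. Attach a new pendant vertex to each copy of each $v\in N_j$, and join the two copies of each $v\notin P_j\cup N_j$. Doubling a matching $M$ of $H$ and adding the available new edges leaves exactly $2\bad_j(M)$ vertices exposed. Conversely, if a matching of $\hat H$ leaves $X$ vertices exposed, its restrictions $M^1,M^2$ to the two copies satisfy $\bad_j(M^1)+\bad_j(M^2)\le X$.

Run Lemma~\ref{lem:low} on $\hat H$. As $\mu(\hat H)\le2\nu$, we get $X\le2\beta_j+4\gamma\nu$. Since $\bad_j(M^2)\ge\beta_j$, the matching $M^{(j)}=M^1$ has $\bad_j(M^{(j)})\le\beta_j+4\gamma\nu$.

\emph{All thresholds.} Start with $M=\emptyset$ and process $j=J,\dots,1$. In the symmetric difference of $M$ and $M^{(j)}$, flip every path component that has at most $1/\gamma$ edges and whose flip decreases $\bad_j(M)$. The components are disjoint, so this takes $O(1/\gamma)$ rounds.

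A flip changes the status of the two ends of the path only, and a cycle changes no status. There are at most $\gamma\nu$ longer paths. Hence after this step,
\[
\bad_j(M)\le\bad_j(M^{(j)})+2\gamma\nu\le\beta_j+6\gamma\nu .
\]
A flip that decreases $\bad_j$ makes neither end $j$-bad. For $j'>j$ we have $P_{j'}\subseteq P_j$ and $N_{j'}\subseteq N_j$, so the flip does not increase $\bad_{j'}$. Thus the final $M$ satisfies the displayed bound for all $j$. By \eqref{eq:layers}, it is within $\eps J\cdot6\gamma\nu=9\gamma\nu\le\eps\mu(H)$ of optimal.
\end{proof}

\subsection{The algorithm}
\begin{enumerate}
\item Set $y_v=0$ for all $v$, $s_e=0$ for all $e$, and $H=\emptyset$.
\item For \emph{epochs} $t=1,\dots,Q$:
\begin{enumerate}
\item Let $p_v$ be $y_v$ rounded down to a multiple of $\eps$, and let $r_{uv}=1-p_u-p_v$.
\item Compute a matching $M_t$ of $H$ using Lemma~\ref{lem:priced} with $d=2Q$.
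\item Call the oracle on $U_t=\{e\in E\setminus H:r_e>0\}$. Put $z_t=(8/\eps)g_t$ and $x_t=\mathbf 1_{M_t}+z_t$.
\item Set $y_v\gets\max\{0,\,y_v+\eta(x_t(v)-1)\}$ and $s\gets s+z_t$. Add to $H$ every edge with $s_e\ge1$.
\end{enumerate}
\item Let $\bar z=s/Q$. Sample each edge $e$ independently with probability $\bar z_e/\eps^3$. A vertex $v$ is \emph{overloaded} if it has more than $(\bar z(v)+\eps)/\eps^3$ sampled edges. Let $H'$ be the set of sampled edges with no overloaded endpoint.
\item Return a $(1+\eps)$-approximate maximum matching of $H\cup H'$, using Lemma~\ref{lem:low}.
\end{enumerate}
Let $\bar x=\frac1Q\sum_tx_t$ and $\bar m=\frac1Q\sum_t\mathbf 1_{M_t}$, so that $\bar x=\bar m+\bar z$.

\subsection{Analysis}
The first lemma shows, in particular, that Steps 2(b) and 3 are well defined.

\begin{lemma}\label{lem:bounds}
At all times, $y_v\le2$ and $H$ has maximum degree at most $2Q$. At the end, $\bar x(v)\le1+2\eps^2$ and $\bar z_e\le\eps^3$.
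\end{lemma}
\begin{proof}
If $y_v\ge1$, then no edge at $v$ is in $U_t$. So $x_t(v)\le1$ and $y_v$ does not increase. Otherwise $y_v$ increases by at most $8\eta/\eps<1$. Thus $y_v\le2$.

The update rule then gives $\sum_{t'\le t}x_{t'}(v)\le t+2/\eta\le(1+2\eps^2)Q$. This bounds $\bar x(v)$. It also bounds the degree of $H$, since each edge of $H$ contributes at least $1$ to the sum. Finally, $s_e$ stops growing once it reaches $1$, so $s_e\le1+8/\eps\le9/\eps=\eps^3Q$.
\end{proof}

\begin{lemma}\label{lem:value}
$|\bar x|\ge(1-5\eps)\mu$.
\end{lemma}
\begin{proof}
Fix a maximum matching $M^*$. Consider an epoch $t$, and let $y^t$, $r$, and $H$ have their values in Step 2(a). By (O1), distinct edges of $M^*\cap(U_t\setminus F_t)$ give distinct vertices of load at least $1/4$. Since $r_e\ge\eps$ on $U_t$,
\[
\langle r,z_t\rangle\ge8|g_t|\ge|M^*\cap(U_t\setminus F_t)| .
\]
Lemma~\ref{lem:priced} gives $r(M_t)\ge r(M^*\cap H)-\eps\mu$. Moreover, $r_e\le1$ everywhere and $r_e\le0$ outside $H\cup U_t$. Therefore
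\[
\langle r,x_t\rangle\ge r(M^*)-\eps\mu-|M^*\cap F_t| .
\]
We have $r(M^*)\ge\mu-\sum_vy^t_v$. As $p_v\ge y^t_v-\eps$, we also have $\langle r,x_t\rangle\le(1+2\eps)|x_t|-\sum_vy^t_vx_t(v)$. Hence
\begin{equation}\label{eq:epoch}
(1+2\eps)|x_t|-\sum_vy_v^t\big(x_t(v)-1\big)\ \ge\ (1-\eps)\mu-|M^*\cap F_t| .
\end{equation}

To bound the price terms, let $\psi(y)=y^2/2+\eta y$. For $y,\ell\ge0$ and $y'=\max\{0,y+\eta(\ell-1)\}$, we claim that
\[
\psi(y')-\psi(y)\le\eta y(\ell-1)+\eta^2\ell^2/2 .
\]
If $y'=y+\eta(\ell-1)$, the left side equals $\eta y(\ell-1)+\eta^2(\ell^2-1)/2$. Otherwise $y'=0$, and the left side is at most $-\eta y\le\eta y(\ell-1)$.

Sum the claim over the epochs. Since $\psi\ge0$, $\psi(0)=0$, and $x_t(v)\le9/\eps$,
\[
\sum_ty_v^t\big(x_t(v)-1\big)\ge-\frac\eta2\sum_tx_t(v)^2\ge-\frac\eps2\sum_tx_t(v).
\]
Summed over $v$, the right side is $-\eps Q|\bar x|$. By (O2), $\sum_t|M^*\cap F_t|\le\eps Q\mu$. Averaging \eqref{eq:epoch} over $t$ now gives $(1+3\eps)|\bar x|\ge(1-2\eps)\mu$.
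\end{proof}

\begin{lemma}\label{lem:round}
$\mathbb E[\mu(H\cup H')]\ge(1-16\eps)|\bar x|/(1+4\eps)$, and $H'$ has maximum degree at most $2/\eps^3$.
\end{lemma}
\begin{proof}
Let $x'=\bar m+\eps^3\mathbf 1_{H'}$. By the definition of $H'$, every load of $x'$ is at most $\bar x(v)+\eps\le1+2\eps$. This gives the degree bound.

Condition on an edge $e$ being sampled, and let $v\in e$. Let $X$ be $\eps^3$ times the number of other sampled edges at $v$. Its mean is at most $\bar z(v)$, and its variance is at most $\eps^3\bar z(v)\le2\eps^3$. The vertex $v$ is overloaded only if $X$ exceeds its mean by $\eps/2$. By Chebyshev's inequality, this has probability at most $8\eps$. Thus $\mathbb E|x'|\ge|\bar m|+(1-16\eps)|\bar z|\ge(1-16\eps)|\bar x|$.

Now let $S$ have odd size. If $|S|\le1/\eps$, we use that $\bar m$ is an average of matchings:
\[
\sum_{e\subseteq S}x'_e\le\frac{|S|-1}2+\eps^3\binom{|S|}2\le(1+\eps^2)\frac{|S|-1}2 .
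\]
If $|S|>1/\eps$, the sum is at most $(1+2\eps)|S|/2\le(1+4\eps)(|S|-1)/2$. So Lemma~\ref{lem:edmonds} applies to $x'/(1+4\eps)$, which is supported on $H\cup H'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:framework}]
By Lemmas~\ref{lem:value} and~\ref{lem:round}, the expected size of the output is at least
\[
\frac{(1-5\eps)(1-16\eps)}{(1+4\eps)(1+\eps)}\,\mu\ge(1-26\eps)\mu .
\]
Lemmas~\ref{lem:low} and~\ref{lem:priced} are applied $Q+1$ times in total, on graphs of degree $O(Q)$. Apart from that, neighbors exchange only the rounded prices and $O(1)$ bits for Step 3.
\end{proof}

\section{Implementation in CONGEST}\label{sec:congest}
\begin{lemma}\label{lem:oracle}
A lenient oracle can be implemented deterministically so that all $Q$ calls together take $O\big(\frac{\log\Delta}{\eps\log\log\Delta}+\eps^{-10}\big)$ CONGEST rounds.
\end{lemma}

\paragraph{Procedure.}
Let
\[
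K=\big\lceil\sqrt{\log\Delta}\big\rceil,\qquad \kappa=\Big\lceil\frac{\log\Delta+2Q}{\eps Q\log K}\Big\rceil .
\]
Between calls, the oracle keeps a fractional matching $q$, initially $q_e=1/\Delta$. A call on $U$ starts with $g=0$ and with a \emph{bid} $b_e=q_e/4$ for each $e\in U$. An edge of $U$ is \emph{active} while both of its endpoints have $g$-load less than $1/4$. The call runs $2K+\kappa$ iterations of the following two steps.
\begin{enumerate}
\item A vertex is \emph{calm} if the bids of its active edges sum to at most $1/(4K)$.
\item Every edge that was active in Step 1 adds $b_e$ to $g_e$. If both its endpoints are calm, it then multiplies $b_e$ by $K$.
\end{enumerate}
The call returns $g$ and the set $F$ of edges that are still active. It sets $q_e\gets q_e/2+b_e$ for $e\in F$, and $q_e\gets q_e/2$ for all other edges of $G$.

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
The active bids at a vertex always sum to at most $1/4$. This holds initially because $q$ is a fractional matching, and it is preserved because bids grow only at calm vertices. Hence $g(v)\le1/2$, and the new $q$ has loads at most $3/4$. Property (O1) holds by the definition of $F$.

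For (O2), consider $e\in F$. In each iteration in which an endpoint of $e$ is not calm, that endpoint gains more than $1/(4K)$ load. Its final load is less than $1/4$, so this happens fewer than $K$ times. Thus $b_e$ is multiplied by $K$ at least $\kappa$ times, and the call multiplies $q_e$ by at least $K^\kappa/4$. Every other call multiplies $q_e$ by $1/2$. If $e$ is skipped $\varphi$ times, then at the end
\[
1\ge q_e\ge\Delta^{-1}4^{-Q}K^{\kappa\varphi},\qquad\text{so}\qquad \varphi\le\frac{\log\Delta+2Q}{\kappa\log K}\le\eps Q .
\]

Both endpoints of $e$ track $q_e$, $b_e$, and $g_e$. An iteration therefore needs only $O(1)$ bits per edge. The total number of iterations is
\[
Q(2K+\kappa)=O\Big(QK+\frac{\log\Delta+Q}{\eps\log K}\Big).
\]
If $Q\le(\log\Delta)^{1/3}$, then $QK=O(\log\Delta/\log\log\Delta)$. Otherwise $QK=O(Q^{5/2})=O(\eps^{-10})$.
\end{proof}

Theorem~\ref{thm:upper} follows from Theorem~\ref{thm:framework} and Lemma~\ref{lem:oracle}, applied with $\eps'=\Theta(\eps)$ such that $\eps'\le\eps/50$ and $1/\eps'$ is an even integer.

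\section{The lower bound}\label{sec:lower}
This section proves the following statement, from which Theorem~\ref{thm:lower} is obtained by choosing parameters.

\begin{theorem}\label{thm:pair}
Let $L\ge1$, and let $k\ge2$ be even. There are bipartite graphs $G_0$ and $G_1$ on a common vertex set such that:
\begin{enumerate}
\item both have maximum degree at most $(32L^2k)^{k+3}$ and $2^{O(Lk^2\log(Lk))}$ vertices;
\item $\mu(G_1)>(1+\frac1{4L})\,\mu(G_0)$;
\item with random identifiers and port numbers, every LOCAL algorithm with at most $Lk$ rounds outputs a matching of the same expected size on both.
\end{enumerate}
\end{theorem}

\subsection{Types and multiplicities}
Let $W=8Lk$. Every vertex will have a \emph{type} $a$, and every type has a \emph{size} $s(a)$. For $i\in[L]$, \emph{level} $i$ consists of
\begin{itemize}
\item a type $A_i$ of size $W-k/2$ and a type $B_i$ of size $W$;
\item $k$ \emph{hubs} $Z_{i,1},\dots,Z_{i,k}$ of size $1$.
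\end{itemize}
Level $L+1$ consists of one type $A_{L+1}$ of size $W$. The total size $N$ satisfies $2LW\le N\le4LW=32L^2k$.

Let $T_i$ be the set of all types in levels greater than $i$. Let $\Lambda_i=\{A_i\}\cup\{Z_{i,j}:j\text{ odd}\}$ for $i\le L$, and $\Lambda_{L+1}=\{A_{L+1}\}$. Each $\Lambda_i$ has total size $W$.

We will assign integer multiplicities $m(a,b)=m(b,a)\ge0$ to pairs of distinct types, and integers $\lambda(a)\ge0$ to types. Unspecified values are zero. A vertex of type $a$ will have $m(a,b)s(b)$ neighbors of type $b\ne a$, and $\lambda(a)$ neighbors of type $a$. The \emph{degree} of $a$ is the sum of these numbers.

\paragraph{The gadget of level $i$.}
We write $Z_j$ for $Z_{i,j}$, and in this paragraph degrees count only the gadget. The gadget has two sides. Initially, the \emph{front} is $\{A_i,Z_1\}$ and the \emph{back} is $\{B_i\}\cup T_i$. Set
\[
m(A_i,B_i)=W,\qquad m(Z_1,a)=W\,s(A_i)\quad\text{for all }a\in T_i .
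\]
Then $A_i$ has degree $u_{-1}=W^2$, and all types in the back have degree $u_0=W\,s(A_i)$. The degree $u_1$ of $Z_1$ lies between $Wu_0$ and $Nu_0$.

We add the other hubs one at a time. For $j=1,\dots,k-1$, suppose $Z_j$ has degree $u_j$, all other types on its side have degree $u_{j-2}$, and all types on the opposite side have degree $u_{j-1}$. Add $Z_{j+1}$ to the opposite side, and set
\[
m(Z_{j+1},a)=u_j-u_{j-2}\quad\text{for every type $a\ne Z_j$ currently on the side of $Z_j$.}
\]
Now all types on the side of $Z_j$ have degree $u_j$. Letting $u_{j+1}$ be the degree of $Z_{j+1}$ restores the supposition.

The types joined to $Z_{j+1}$ have total size between $W/2\ge8$ and $N$. Starting from $u_1\ge2\max\{u_0,u_{-1}\}$, induction gives $u_j\ge2u_{j-2}$ and $4u_j\le u_{j+1}\le Nu_j$. So the multiplicities are positive, and every $u_j$ is a multiple of $W$ that is at most $N^{k+2}$.

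In the end, the front is $\Lambda_i$ and all its types have the same degree $p_i$. All types in the back except $Z_k$ have the same degree $q_i$. We will use the following fact:
\begin{equation}\label{eq:same}
\text{all types in $T_i$ have the same gadget multiplicity to any given type of level $i$.}
\end{equation}

\paragraph{Equalizing the degrees.}
Let $\Delta_0=2LW\cdot N^{k+2}\le N^{k+3}$ and $p_{L+1}=0$. For $i\in[L]$ and each $a\in\Lambda_{i+1}$, add the \emph{link}
\[
m(B_i,a)=\frac{\Delta_0-(q_1+\dots+q_i)-p_{i+1}}W ,
\]
which is a positive integer. Each type in $\Lambda_{i+1}$ now has degree exactly $\Delta_0$, and $B_i$ has degree $\Delta_0-p_{i+1}$. Each even hub has degree at most $LN^{k+2}<\Delta_0$. Choose $\lambda$ on the types $B_i$ and the even hubs so that their degrees become $\Delta_0$. Thus
\begin{equation}\label{eq:deg}
\text{the types in $\Lambda_1$ have degree $p_1$, and all other types have degree $\Delta_0$.}
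\end{equation}

These values define $G_0$. To define $G_1$, decrease $m(B_L,A_{L+1})$ by $1$, and increase both $\lambda(B_L)$ and $\lambda(A_{L+1})$ by $W$. No degree changes.

\subsection{The two graphs}
For each of the two sets of values, form a bipartite \emph{base multigraph}. It has $s(a)$ left vertices and $s(a)$ right vertices of each type $a$. For $a\neq b$, join each left vertex of type $a$ to each right vertex of type $b$ by $m(a,b)$ parallel edges. Join the $x$-th left and the $x$-th right vertex of type $a$ by $\lambda(a)$ parallel edges, for each $x\in[s(a)]$. Both base multigraphs have the same number $D\le N\Delta_0$ of edges. Label their edges with $[D]$.

By Lemma~\ref{lem:girth}, take a $D$-regular bipartite graph $\Gamma$ of girth at least $2Lk+4$, with $h=D^{O(Lk)}$ vertices on each side. Color its edges properly with $[D]$, using K\H onig's theorem.

The vertices of our graph are the pairs $(\alpha,w)$, where $\alpha$ is a base vertex and $w$ is a vertex of $\Gamma$ on the same side. The pair has the type of $\alpha$. Join $(\alpha,w)$ to $(\alpha',w')$ if $ww'$ is an edge of $\Gamma$ whose color labels a base edge $\alpha\alpha'$.

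Each base edge at $\alpha$ gives $(\alpha,w)$ exactly one neighbor, and these neighbors have distinct second coordinates. So the graph is simple and has the prescribed numbers of neighbors of each type. A cycle projects to a closed non-backtracking walk in $\Gamma$, so the girth is at least $2Lk+4$. There are $2Nh$ vertices, which proves Part 1.

\begin{lemma}\label{lem:gap}
$\mu(G_1)>(1+\frac1{4L})\,\mu(G_0)$.
\end{lemma}
\begin{proof}
In $G_0$, no edge joins two vertices with types in $\{A_1,\dots,A_{L+1}\}$. The other vertices thus form a vertex cover, and
\[
\mu(G_0)\le2hL(W+k)\le18hL^2k .
\]
In the base multigraph of $G_1$, match the vertices of type $A_i$ on both sides into $B_i$, for each $i\le L$. Also match the vertices of type $A_{L+1}$ to each other. Each base edge gives $h$ disjoint edges of $G_1$, so
\[
\mu(G_1)\ge h\big(2L(W-k/2)+W\big)=2hL(W+k)+5hLk .
\]
The ratio is therefore at least $1+\frac5{18L}$.
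\end{proof}

\subsection{Indistinguishability}
We define a sequence $\cP_0,\cP_1,\dots,\cP_{t^*}$ of partitions of the types. The partition $\cP_0$ has a single part. Each later partition splits one more \emph{item} off into a part of its own, in the order
\[
\Lambda_1,\ Z_{1,k},\dots,Z_{1,1},\ B_1,\quad \Lambda_2,\ Z_{2,k},\dots,Z_{2,1},\ B_2,\quad\dots,\quad \Lambda_L,\ Z_{L,k},\dots,Z_{L,1}.
\]
Once the hubs of level $i$ are split off, $A_i$ is alone in its part. We have $t^*=L(k+2)-1\ge Lk+1$. The types $B_L$ and $A_{L+1}$ are never separated.

\begin{lemma}\label{lem:refine}
For $t<t^*$, $X\in\cP_{t+1}$, and $Y\in\cP_t$, there is a number $d(X,Y)$ with the following property. In both $G_0$ and $G_1$, every vertex with type in $X$ has exactly $d(X,Y)$ neighbors with types in $Y$.
\end{lemma}
\begin{proof}
The two graphs differ only within $\{B_L,A_{L+1}\}$. This set lies in one part of $\cP_t$, and degrees are unchanged. So it suffices to consider $G_0$, and only parts $X$ with more than one type.

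By \eqref{eq:deg}, all types in $X$ have the same degree. This settles $t=0$. For $t\ge1$, it means that we may leave one part $Y$ unchecked. We leave out the part $U\in\cP_t$ that contains $A_{L+1}$. There are three cases, according to the item split off in $\cP_{t+1}$.

\paragraph{Case 1: the item is $B_i$.}
Then $X=T_i$, and each $Y\ne U$ is a single type of level at most $i$ other than $B_i$. There are no links between $X$ and $Y$, so \eqref{eq:same} applies.

\paragraph{Case 2: the item is $\Lambda_{i+1}$, with $i\ge1$.}
Then $X$ is $\Lambda_{i+1}$ or $T_i\setminus\Lambda_{i+1}$, and each $Y\ne U$ is a single type of level at most $i$. Gadget edges are handled by \eqref{eq:same}. The link from $B_i$ has one multiplicity on all of $\Lambda_{i+1}$, and is absent on the rest of $T_i$.

\paragraph{Case 3: the item is $Z_{i,j}$.}
Let $\Lambda\in\cP_t$ be the part containing $A_i$. Then $X$ is $\Lambda\setminus\{Z_{i,j}\}$, which lies in the front of gadget $i$, or $U\setminus\{Z_{i,j}\}$, which lies in its back. There are three kinds of parts $Y\ne U$.
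\begin{itemize}
\item $Y$ is a single type of level less than $i$. The argument of Case 2 applies, since $X$ is contained in $\Lambda_i$ or disjoint from it.
\item $Y=\{Z_{i,j'}\}$ with $j'>j$. If this hub is on the same side of the gadget as $X$, it has no edges to $X$. Otherwise, $X$ contains no hub of level $i$ with index $j$ or more. So all types in $X$ were present when $Z_{i,j'}$ was added, none of them is $Z_{i,j'-1}$, and all received the same multiplicity.
\item $Y=\Lambda$. If $X$ is in the front, it has no edges to $\Lambda$. Otherwise $Z_{i,k}\notin X$, so each vertex with type in $X$ has exactly $q_i$ neighbors with types in $\Lambda_i$. Subtracting the neighbors in the hubs already split off, which we just counted, gives the claim.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
It remains to prove Part 3. Let $R=Lk+1\le t^*$, and fix a vertex $v$. By the girth bound, its radius-$R$ neighborhood is a tree in both graphs.

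We build an isomorphism between the two trees from the root down, so that paired vertices at depth $j$ have types in the same part of $\cP_{R-j}$. Consider a pair at depth $j<R$. By Lemma~\ref{lem:refine}, its two vertices have equally many neighbors in each part of $\cP_{R-j-1}$. Their parents, if any, lie in the same part of that partition, since they do so in a finer one. So the children can be paired as required.

Assign identifiers by a uniformly random permutation, and number the ports at random. After at most $Lk$ rounds, the view of $v$ has the same distribution in $G_0$ and $G_1$. Hence $v$ is matched with the same probability in both. The expected size of the output is half the sum of these probabilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $L=\lfloor1/(4\eps)\rfloor$. By Theorem~\ref{thm:pair}, an algorithm with at most $Lk$ rounds has expected output size at most $\mu(G_0)<\mu(G_1)/(1+\eps)$ on $G_1$. So it fails for some assignment of identifiers and ports.

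Choose the largest even $k$ with $(32L^2k)^{k+3}\le\Delta$. The assumption $\Delta\ge(2/\eps)^{10}$ ensures $k\ge2$. Maximality gives $k=\Omega(\log\Delta/\log(\log\Delta/\eps))$. The number of vertices is $\Delta^{O(Lk)}$, which gives the first two claims.

For the last claim, decrease $L$ by a constant factor if needed, so that $L\le c'\log n/\log\log n$ for a small constant $c'$. Then take an even $k=\Theta(\sqrt{\log n/(L\log\log n)})$, with $k\ge2$, for which the graphs have at most $n$ vertices. Pad them with isolated vertices.
\end{proof}

Corollary~\ref{cor:tight} follows. For small enough $c$, the additive term in Theorem~\ref{thm:upper} is $O(\sqrt{\log\Delta}\log^*\Delta)$. In the same range, $\log(\log\Delta/\eps)=O(\log\log\Delta)$, and the hard graphs have fewer than $2^\Delta$ vertices.

\appendix
\section{Implementation in MPC}\label{sec:mpc}
We prove Theorem~\ref{thm:mpc}. Outside the oracle, the framework only aggregates over the edges at a vertex and runs CONGEST algorithms on graphs of degree $\poly(1/\eps)$. This takes $\poly(1/\eps)\log^*n$ MPC rounds. It remains to implement a lenient oracle, for which we use the sparsification technique of Ghaffari and Uitto \cite{GU19}.

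\paragraph{Procedure.}
Again keep a fractional matching $q$, initially $1/\Delta$. A call on $U$ sets $b_e=q_e$ on $U$ and $b_e=0$ elsewhere, and runs $\tau=\lceil(\log\Delta+Q)/(\eps Q)\rceil$ steps. In a step, each unfrozen vertex estimates $b(v)$ to within $1/8$, and \emph{freezes} if the estimate is at least $3/8$. Then each edge with no frozen endpoint doubles $b_e$. The call returns $g=b$ and the set $F$ of edges of $U$ with no frozen endpoint, and sets $q\gets(q+b)/2$.

\paragraph{Correctness.}
A vertex that does not freeze has load less than $1/2$ before the doubling, so $b$ remains a fractional matching. A frozen vertex has load at least $1/4$, which gives (O1). Each call multiplies $q_e$ by at least $1/2$, and by at least $2^\tau/2$ if $e$ is skipped. So $e$ is skipped at most $(\log\Delta+Q)/\tau\le\eps Q$ times, which gives (O2).

\paragraph{Round complexity.}
Split the steps into blocks of at most $w=\lfloor c_\delta\sqrt{\log n}\rfloor$. At the start of a block, let $\pi_e=\min\{1,C2^wb_e\log n\}$ for a large constant $C$. For each step of the block, draw an independent sample that contains $e$ with probability $\pi_e$. In that step, $v$ estimates its load by the sum of $b_e/\pi_e$ over its sampled edges, using the current $b$.

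The sample is independent of the current $b$, and each term with $\pi_e<1$ is at most $1/(C\log n)$. By a Chernoff bound, all estimates are within $1/8$ with high probability. Also with high probability, the union of the samples has maximum degree $O(w2^w\log n)$.

The step at which $v$ freezes depends only on its $w$-hop neighborhood in this union. For small enough $c_\delta$, that neighborhood has size at most $n^{\delta/2}$. All these neighborhoods can be collected in $O(\log w)$ rounds by repeatedly doubling the radius. The freezing times then determine $b$, which is updated in $O(1)$ rounds. All numbers have $\poly(\log n)$ bits.

The $Q$ calls thus take
\[
O\big(Q\lceil\tau/w\rceil\log\log n\big)=O\big((\eps^{-1}\sqrt{\log n}+\poly(1/\eps))\log\log n\big)
\]
rounds. If a high-probability event fails, we may output the empty matching. This changes the expected size by a factor of $1-1/n$, which is absorbed by rescaling $\eps$. \qed

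\begin{thebibliography}{AJJST22}\small
\bibitem[AG18]{AG18} K.~J. Ahn and S. Guha. Access to data and number of iterations: Dual primal algorithms for maximum matching under resource constraints. \emph{ACM Trans. Parallel Comput.}, 2018.
\bibitem[AJJST22]{AJJST22} S. Assadi, A. Jambulapati, Y. Jin, A. Sidford, and K. Tian. Semi-streaming bipartite matching in fewer passes and optimal space. SODA 2022.
\bibitem[AKO18]{AKO18} M. Ahmadi, F. Kuhn, and R. Oshman. Distributed approximate maximum matching in the CONGEST model. DISC 2018.
\bibitem[ALT21]{ALT21} S. Assadi, S.~C. Liu, and R.~E. Tarjan. An auction algorithm for bipartite matching in streaming and massively parallel computation models. SOSA 2021.
\bibitem[Ass24]{Ass24} S. Assadi. A simple $(1-\eps)$-approximation semi-streaming algorithm for maximum (weighted) matching. SOSA 2024.
\bibitem[BCGS17]{BCGS17} R. Bar-Yehuda, K. Censor-Hillel, M. Ghaffari, and G. Schwartzman. Distributed approximation of maximum independent set and maximum matching. PODC 2017.
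\bibitem[BEKS19]{BEKS19} R. Ben-Basat, G. Even, K. Kawarabayashi, and G. Schwartzman. Optimal distributed covering algorithms. DISC 2019.
\bibitem[BFHR19]{BFHR19} S. Behnezhad, A. Farhadi, M. Hajiaghayi, and N. Reyhani. Stochastic matching with few queries: New algorithms and tools. SODA 2019.
\bibitem[Che26]{Che26} J. Chen. Faster semi-streaming and dynamic approximate maximum weight matchings in general graphs: A unified framework. arXiv:2611.02105.
\bibitem[CL23]{CL23} Y.-J. Chang and Z. Li. The complexity of distributed approximation of packing and covering integer linear programs. PODC 2023.
\bibitem[Edm65]{Edm65} J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. \emph{J. Res. Nat. Bur. Standards B}, 1965.
\bibitem[ES63]{ES63} P. Erd\H os and H. Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss. Z. Univ. Halle}, 1963.
\bibitem[FMU22]{FMU22} M. Fischer, S. Mitrovi\'c, and J. Uitto. Deterministic $(1+\eps)$-approximate maximum matching with $\poly(1/\eps)$ passes in the semi-streaming model and beyond. STOC 2022.
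\bibitem[GSZ11]{GSZ11} M.~T. Goodrich, N. Sitchinava, and Q. Zhang. Sorting, searching, and simulation in the MapReduce framework. ISAAC 2011.
\bibitem[GU19]{GU19} M. Ghaffari and J. Uitto. Sparsifying distributed algorithms with ramifications in massively parallel computation and centralized local computation. SODA 2019.
\bibitem[Har19]{Har19} D.~G. Harris. Distributed local approximation algorithms for maximum matching in graphs and hypergraphs. FOCS 2019.
\bibitem[IKY25]{IKY25} T. Izumi, N. Kitamura, and Y. Yamaguchi. Forgetting alternation and blossoms: A new framework for fast matching augmentation and its applications to sequential/distributed/streaming computation. arXiv:2511.08210.
\bibitem[KMNT20]{KMNT20} M. Kapralov, S. Mitrovi\'c, A. Norouzi-Fard, and J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. SODA 2020.
\bibitem[KMW16]{KMW16} F. Kuhn, T. Moscibroda, and R. Wattenhofer. Local computation: Lower and upper bounds. \emph{J. ACM}, 2016.
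\bibitem[LPP15]{LPP15} Z. Lotker, B. Patt-Shamir, and S. Pettie. Improved distributed approximate matching. \emph{J. ACM}, 2015.
\bibitem[MS25]{MS25} S. Mitrovi\'c and W.-H. Sheu. A framework for boosting matching approximation: parallel, distributed, and dynamic. arXiv:2503.01147.
\bibitem[PR01]{PR01} A. Panconesi and R. Rizzi. Some simple distributed algorithms for sparse networks. \emph{Distributed Computing}, 2001.
\bibitem[Ter26]{Ter26} T. Terao. Improved pass complexity for semi-streaming matching in general graphs via budgeted price approach. arXiv:2610.22718.
\end{thebibliography}
\end{document}
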